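\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Tiles of the line are spectral]{Spectrality of tiles of the line and the Coven--Meyerowitz conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42C15, 05B45, 11B75, 20K01}
\keywords{Spectrality, tiling, Fuglede's conjecture, cyclotomic polynomials}

\begin{abstract}
We prove the Coven--Meyerowitz conjecture, which characterizes the finite sets that tile the integers by translations. It follows that every bounded measurable tile of the real line is spectral. This is the ``tiling implies spectral'' half of Fuglede's conjecture in dimension one. The main step is a structure theorem for factorizations of finite abelian groups with a cyclic Sylow subgroup. It also shows that every factorization of a nontrivial finite cyclic group is quasi-periodic in the sense of Haj\'os. We give applications to periods of tilings and to singular spectral measures on curves and Cantor sets.
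\end{abstract}

\maketitle

\section{Introduction}

A probability measure $\mu$ on $\RR^d$ is {\bf spectral} if $L^2(\mu)$ has an orthonormal basis of the form $\{e^{2\pi i\lambda\cdot x}:\lambda\in\Lambda\}$, and $\Lambda$ is then a {\bf spectrum}. A set $\Omega$ of finite positive measure is a {\bf spectral set} if its normalized Lebesgue measure is spectral. It is a {\bf tile} if $\sum_{t\in T}\one_\Omega(x-t)=1$ almost everywhere for some countable set $T$.

Fuglede \cite{Fug} conjectured in 1974 that the spectral sets are exactly the tiles. This is true for convex bodies \cite{LM}. In general both implications fail for $d\ge3$ \cite{Tao,KM1,KM2,FMM}, and Zhang \cite{Zh} recently showed that both fail for $d=2$. On the line the conjecture is known for unions of two or three intervals \cite{La1,BKKM,Shi2}. See \cite{TZ,SW} for recent progress on the associated problem in cyclic groups.

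The line also matters for singular measures. Kolountzakis and Lai \cite{KLai} proved that many curves and unions of segments are not spectral. Their discussion of the positive examples centres on one mechanism: the measure projects one-to-one onto Lebesgue measure on a tile of a line, and a spectrum of that tile is then a spectrum of the measure. This requires knowing that the tile is spectral, which has been available only in special cases. Our purpose is to prove it in general.

\begin{theorem}\label{thm:line}
Every bounded measurable set that tiles $\RR$ by translations is spectral.
\end{theorem}

The content of Theorem \ref{thm:line} is arithmetic. For a finite nonempty $A\subset\ZZ$ put $A(X)=\sum_{a\in A}X^a$. Write $\Phi_d$ for the $d$-th cyclotomic polynomial, so that $\Phi_d\mid A$ means that $A(X)$ vanishes at the primitive $d$-th roots of unity. Let $S_A$ be the set of prime powers $s>1$ with $\Phi_s\mid A$. Coven and Meyerowitz \cite{CM} introduced two conditions.
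\begin{itemize}
\item[(T1)] $\#A=\prod_{s\in S_A}\Phi_s(1)$.
\item[(T2)] If $s_1,\dots,s_k\in S_A$ are powers of distinct primes, then $\Phi_{s_1\cdots s_k}\mid A$.
\end{itemize}
They showed that the two conditions together imply that $A$ tiles $\ZZ$, and that every tile satisfies (T1). The statement that every tile satisfies (T2) is the {\bf Coven--Meyerowitz conjecture}. {\L}aba \cite{La2} showed that (T1) and (T2) imply spectrality, and the passage from $\ZZ$ to $\RR$ goes back to Lagarias and Wang \cite{LW1,LW2}; see also \cite{DL}.

Condition (T2) was proved in \cite{CM} when $\#A$ has at most two distinct prime factors. For tilings of square-free period it follows from a theorem of Tijdeman \cite{Tij}; see \cite{Shi1}. The strongest previous results are due to {\L}aba and Londner \cite{LL1,LL2,LL3}. They cover the periods $p_1^{n_1}p_2^{n_2}p_3\cdots p_k$ and $(p_1p_2p_3)^2$, and certain periods in which one prime is much larger than the others. We remove all restrictions.

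\begin{theorem}\label{thm:CM}
A finite nonempty set $A\subset\ZZ$ tiles $\ZZ$ by translations if and only if it satisfies {\rm(T1)} and {\rm(T2)}.
\end{theorem}

The following consequences of the conjecture were anticipated in \cite{CM,KM3,LZ}. The best unconditional bound that we know of for the period in Corollary \ref{cor:period} is $\exp(c(\log D)^2/\log\log D)$, from \cite{LZ}.

\begin{corollary}\label{cor:period}
A finite tile of $\ZZ$ of diameter $D\ge1$ has a tiling of period at most $2D$. Whether a set of diameter $D$ tiles $\ZZ$ can be decided in time polynomial in $D$.
\end{corollary}

We also obtain two geometric criteria for the spectrality of singular measures. The first applies, for instance, to arc length on a finite union of segments.

\begin{corollary}\label{cor:singular}
\begin{enumerate}
\item Let $\mu$ be a compactly supported probability measure on $\RR^d$ and let $e$ be a unit vector. Suppose that $x\mapsto e\cdot x$ is one-to-one on a Borel set of full $\mu$-measure and carries $\mu$ to normalized Lebesgue measure on a tile of $\RR$. Then $\mu$ has a spectrum contained in the line $\RR e$.
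\item Let $N\ge2$, and let $A\subset\ZZ$ be a set of representatives of a tile of $\ZZ_N=\ZZ/N\ZZ$. Let $\mu_{N,A}$ be the distribution of $\sum_{j\ge1}a_jN^{-j}$, with the $a_j$ independent and uniform in $A$. Then $\mu_{N,A}$ is spectral.
\end{enumerate}
\end{corollary}

\subsection{Idea of the proof and layers of a factorization.}
For subsets $A,B$ of a finite abelian group $G$ we write $A\oplus B=G$, and speak of a {\bf factorization}, if each element of $G$ equals $a+b$ for exactly one pair $(a,b)\in A\times B$. If $G=\ZZ_q\times H$, the {\bf layers} of $A$ are the possibly empty sets
$$
A_x=\{a\in H:(x,a)\in A\},\qquad x\in\ZZ_q.
$$
All our results follow from one theorem about layers.

\begin{theorem}\label{thm:layers}
Let $p$ be a prime, $n\ge1$, $q=p^n$ and $m=p^{n-1}$. Let $H$ be a finite abelian group whose order is not divisible by $p$, and let $A\oplus B=\ZZ_q\times H$. Then, after interchanging $A$ and $B$ if necessary,
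\begin{equation}\label{eq:layers}
A_x+B_y=A_{x+m}+B_y\qquad\text{for all }x,y\in\ZZ_q.
\end{equation}
\end{theorem}

To prove it we fix $z\in H$ and study the set $W_z$ of pairs $(x,y)$ with $z\in A_x+B_y$. This set splits into $m$ pieces of $p$ points, each horizontal or vertical. We must show that all the pieces, for all $z$, have the same direction. For this we encode $W_z$ as a polynomial in two variables and reduce it modulo $p$. Its expansion at $(1,1)$ begins with a single monomial of degree $q-1$ that does not depend on $z$, and this monomial determines the direction of every piece.

The framework is that of {\L}aba and Londner. The division into pieces is their splitting lemma \cite{LL3}, which rests on a theorem of Sands \cite{Sa2}. The induction that leads from \eqref{eq:layers} to (T2) is a form of their slab reduction \cite{LL1}, which they conjectured to be always available. We include proofs of both. The new step is Lemma \ref{lem:lowest}, together with its use in Section \ref{ss:proof3}. For $n=1$, Theorem \ref{thm:layers} follows from Tijdeman's theorem, whose proof also uses reduction modulo a prime.

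Theorem \ref{thm:layers} also bears on an older question. A factorization $A\oplus B=G$ is {\bf quasi-periodic} if there are a subgroup $\{g_0=0,g_1,\dots,g_{r-1}\}$ of order $r>1$ and a partition of one factor, say $A$, into sets $A^{(0)},\dots,A^{(r-1)}$ such that $A^{(k)}+B=A^{(0)}+B+g_k$ for every $k$. Haj\'os \cite{Haj} asked whether all factorizations are of this kind. Sands \cite{Sa1} found a counterexample in a non-cyclic group.

\begin{corollary}\label{cor:hajos}
If a finite abelian group has a nontrivial cyclic Sylow subgroup, then all its factorizations are quasi-periodic. In particular this holds for $\ZZ_N$, $N\ge2$.
\end{corollary}

Section \ref{s:prelim} collects standard tools. Theorem \ref{thm:layers} is proved in Section \ref{s:layers}, Theorem \ref{thm:CM} in Section \ref{s:CM}, and Theorem \ref{thm:line} in Section \ref{s:line}. Section \ref{s:open} contains remarks and questions.

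\section{Preliminaries}\label{s:prelim}

\subsection{Dilations.}
The first lemma is Tijdeman's theorem \cite{Tij}, with the proof from \cite{CM}. The version for the circle $\TT=\RR/\ZZ$ appears in \cite{GGRT}.

\begin{lemma}\label{lem:dilation}
Let $G$ be a finite abelian group or $\TT$. Let $E\subset G$ be measurable and let $b_1,\dots,b_k\in G$ satisfy $\sum_j\one_E(x-b_j)=1$ a.e. Then $\sum_j\one_E(x-rb_j)=1$ a.e.\ for every positive integer $r$ coprime to $k$.
\end{lemma}

\begin{proof}
By iteration we may assume that $r$ is prime. Put $\nu=\sum_j\delta_{b_j}$. The convolution power $\nu^{*r}$ is congruent to $\sum_j\delta_{rb_j}$ modulo $r$, and $\nu^{*r}*\one_E=k^{r-1}\equiv1\pmod r$. So the function $\sum_j\one_E(x-rb_j)$, which takes nonnegative integer values, is at least $1$ a.e. Its mean is $1$, so it equals $1$ a.e.
\end{proof}

\subsection{Tilings of the integers.}
For finite sets of integers, $A\oplus B=\ZZ_N$ means that each residue class modulo $N$ contains $a+b$ for exactly one pair $(a,b)\in A\times B$. Every tiling of $\ZZ$ by a finite set is periodic \cite{New}. Hence $A$ tiles $\ZZ$ if and only if $A\oplus B=\ZZ_N$ for some $B$ and $N$. The next two results are from \cite{CM}.

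\begin{lemma}\label{lem:T1}
If $A\oplus B=\ZZ_N$, then $A$ and $B$ satisfy {\rm(T1)}, and the set of prime powers dividing $N$ is the disjoint union of $S_A$ and $S_B$.
\end{lemma}

\begin{proof}
We have $A(X)B(X)\equiv1+X+\dots+X^{N-1}$ modulo $X^N-1$. So every prime power dividing $N$ belongs to $S_A\cup S_B$. Also $\prod_{s\in S_A}\Phi_s(1)$ divides $A(1)=\#A$, and likewise for $B$. Since $\Phi_s(1)=p$ when $s$ is a power of the prime $p$,
$$
N=\#A\cdot\#B\ \ge\prod_{s\in S_A}\Phi_s(1)\prod_{s\in S_B}\Phi_s(1)\ \ge\prod_{\substack{s\mid N\\ s\text{ prime power}}}\Phi_s(1)=N.
$$
Equality holds throughout, which gives both claims.
\end{proof}

\begin{known}[{\cite[Theorem A]{CM}} and its proof]\label{known:CM}
If $A$ satisfies {\rm(T1)} and {\rm(T2)}, then $A\oplus B=\ZZ_L$ for some $B$, where $L$ is the least common multiple of the elements of $S_A$.
\end{known}

\subsection{Tilings of the line.}
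We use the following case of a theorem of Leptin and M\"uller \cite{LeM} and of Kolountzakis and Lagarias \cite{KLag}.

\begin{known}\label{known:KL}
Let $\Omega\subset\RR$ be bounded and of positive measure, and let $T\subset\RR$ satisfy $\sup_x\#(T\cap[x,x+1])<\infty$. If $\sum_{t\in T}\one_\Omega(x-t)=1$ a.e., then $T$ is a finite union of two-sided infinite arithmetic progressions.
\end{known}

\section{Proof of Theorem \ref{thm:layers}}\label{s:layers}

Throughout this section $p,q,m,H,A,B$ are as in Theorem \ref{thm:layers}. For $z\in H$ let
$$
W_z=\{(x,y)\in\ZZ_q\times\ZZ_q:\ z\in A_x+B_y\}.
$$
Identity \eqref{eq:layers} says that every $W_z$ is invariant under translation by $(m,0)$.

\subsection{Rows and columns.}
A {\bf row} is a set of the form $\{(x+km,y):0\le k<p\}$. A {\bf column} is a set of the form $\{(x,y+km):0\le k<p\}$. For $w\in\ZZ_m$ put
$$
W_{z,w}=\{(x,y)\in W_z:\ x+y\equiv w\pmod m\}.
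$$

\begin{lemma}\label{lem:split}
Let $z\in H$.
\begin{enumerate}
\item For each $(x,y)\in W_z$ there is exactly one pair $(a,b)\in A_x\times B_y$ with $a+b=z$.
\item For each unit $r$ of $\ZZ_q$, the map $(x,y)\mapsto x+ry$ is a bijection from $W_z$ onto $\ZZ_q$.
\item Each $W_{z,w}$ is a row or a column.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a unit $r$, choose a positive integer $r'$ with $r'\equiv r\pmod q$ and $r'\equiv1\pmod{\#H}$. It is coprime to $q\cdot\#H$, and hence to $\#B$. By Lemma \ref{lem:dilation}, each element of $\ZZ_q\times H$ equals $(x+ry,\,a+b)$ for exactly one choice of $(x,a)\in A$ and $(y,b)\in B$. This proves (1) and (2).

By (2) with $r=1$, the set $W_{z,w}$ has $p$ points. Let $(\xi,\eta)$ be the difference of two distinct ones. Then $\xi+\eta$ is a nonzero multiple of $m$, so it has order $p$ in $\ZZ_q$. If $\xi$ and $\eta$ had the same order, we would have $\xi+r\eta=0$ for some unit $r$, contrary to (2). So their orders differ, and the order of $\xi+\eta$ is the larger of the two. Thus one of $\xi,\eta$ has order $p$ and the other is zero.

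Any two points of $W_{z,w}$ therefore agree in one coordinate and differ by a multiple of $m$ in the other. If two of them share the second coordinate, then all of them do, because a point with a different second coordinate would have to share its first coordinate with both. In that case $W_{z,w}$ is a row. Otherwise it is a column.
\end{proof}

\subsection{The lowest term modulo $p$.}
Let $K$ be an algebraic closure of the field with $p$ elements. We work in $K[X,Y]$ and put
$$
u=X-1,\qquad v=Y-1.
$$
In characteristic $p$ we have $X^q-1=u^q$ and $X^m-1=u^m$. Consequently
\begin{equation}\label{eq:charp}
\sum_{x=0}^{q-1}X^x=u^{q-1},\qquad
\sum_{x=0}^{m-1}X^x=u^{m-1},\qquad
\sum_{k=0}^{p-1}X^{km}=u^{q-m}.
\end{equation}
Let $I$ be the ideal spanned by the monomials $u^iv^j$ with $i+j\ge q$. We represent elements of $\ZZ_q$ by $0,\dots,q-1$. Since $I$ contains $X^q-1$ and $Y^q-1$, this choice has no effect modulo $I$. Define
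$$
P_z(X,Y)=\sum_{(x,y)\in W_z}X^xY^y\in K[X,Y].
$$

\begin{lemma}\label{lem:lowest}
There are integers $\alpha,\beta\ge0$ with $\alpha+\beta=q-1$ such that
$$
P_z\equiv u^\alpha v^\beta\pmod I\qquad\text{for every }z\in H.
$$
\end{lemma}

\begin{proof}
Let $h=\#H$, which is nonzero in $K$. There are exactly $h$ homomorphisms $\chi:H\to K^\times$, and they satisfy the usual orthogonality relations. For each of them put
$$
f_\chi(X)=\sum_{(x,a)\in A}\chi(a)X^x,\qquad
g_\chi(X)=\sum_{(y,b)\in B}\chi(b)X^y.
$$
By Lemma \ref{lem:split}(1), $f_\chi(X)g_\chi(Y)=\sum_{z\in H}\chi(z)P_z(X,Y)$. Fourier inversion on $H$ gives
\begin{equation}\label{eq:inversion}
P_z(X,Y)=h^{-1}\sum_\chi\chi(z)^{-1}f_\chi(X)g_\chi(Y).
\end{equation}
On the other hand, $A\oplus B=\ZZ_q\times H$ and \eqref{eq:charp} give
\begin{equation}\label{eq:diagonal}
f_\chi(X)g_\chi(X)\equiv\Big(\sum_{z\in H}\chi(z)\Big)u^{q-1}\pmod{u^q}.
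\end{equation}
Write $\ord$ for the order of vanishing at $X=1$, with $\ord0=\infty$.

If $\chi\ne1$, the right side of \eqref{eq:diagonal} is zero, so $\ord f_\chi+\ord g_\chi\ge q$. Every monomial $u^iv^j$ that occurs in $f_\chi(X)g_\chi(Y)$ has $i\ge\ord f_\chi$ and $j\ge\ord g_\chi$. Hence $f_\chi(X)g_\chi(Y)\in I$.

If $\chi=1$, the right side of \eqref{eq:diagonal} is $hu^{q-1}\ne0$. So $\alpha=\ord f_1$ and $\beta=\ord g_1$ satisfy $\alpha+\beta=q-1$, and the lowest coefficients of $f_1$ and $g_1$ have product $h$. Hence $f_1(X)g_1(Y)\equiv hu^\alpha v^\beta\pmod I$.

Substituting both conclusions into \eqref{eq:inversion} proves the lemma.
\end{proof}

\subsection{All pieces have the same direction.}\label{ss:proof3}

\begin{proof}[Proof of Theorem \ref{thm:layers}]
Define a $K$-linear map $\pi:K[X,Y]\to K[u]/(u^m)$ on the basis $u^iv^j$ by
$$
\pi(u^iv^j)=\begin{cases}u^{\,i+j-(q-m)}&\text{if }i\ge q-m,\\ 0&\text{if }i<q-m.\end{cases}
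$$
Checking on monomials gives three properties, valid for every $F\in K[X,Y]$.
\begin{itemize}
\item[(a)] $\pi$ vanishes on $I$. Indeed, $i+j\ge q$ implies $i+j-(q-m)\ge m$.
\item[(b)] $\pi(u^{q-m}F)=F(X,X)$ modulo $u^m$.
\item[(c)] $\pi(v^{q-m}F)=0$. Indeed, a monomial with $j\ge q-m$ either has $i<q-m$, or has $i+j\ge2(q-m)\ge q$ and lies in $I$.
\end{itemize}
The target of $\pi$ is $K[X]/(X^m-1)$, which has the basis $X^w$, $w\in\ZZ_m$.

Fix $z\in H$ and $w\in\ZZ_m$, and pick a point $(x,y)\in W_{z,w}$. If $W_{z,w}$ is a row, then by \eqref{eq:charp} it contributes $u^{q-m}X^xY^y$ to $P_z$ modulo $I$. By (b), $\pi$ sends this to $X^{x+y}=X^w$. If $W_{z,w}$ is a column, it contributes $v^{q-m}X^xY^y$, which $\pi$ sends to $0$ by (c). Summing over $w$ and using (a) and Lemma \ref{lem:split}(3), we obtain
\begin{equation}\label{eq:count}
\pi(P_z)=\sum_{w:\ W_{z,w}\text{ is a row}}X^w.
\end{equation}
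By (a), Lemma \ref{lem:lowest} and \eqref{eq:charp}, we also have
$$
\pi(P_z)=\pi(u^\alpha v^\beta)=
\begin{cases}u^{m-1}=\sum_{w\in\ZZ_m}X^w&\text{if }\alpha\ge q-m,\\ 0&\text{if }\alpha<q-m.\end{cases}
$$

Now compare coefficients with \eqref{eq:count}, remembering that $\alpha$ does not depend on $z$. If $\alpha\ge q-m$, every $W_{z,w}$ is a row. Then every $W_z$ is invariant under $(m,0)$, which is \eqref{eq:layers}. If $\alpha<q-m$, every $W_{z,w}$ is a column, and \eqref{eq:layers} holds with $A$ and $B$ interchanged.
\end{proof}

\begin{example}
Let $q=4$. The set $W=\{(0,0),(2,0),(1,0),(1,2)\}$ has the bijection property of Lemma \ref{lem:split}(2), yet it consists of one row and one column. Its polynomial is $u^2+(1+u)v^2$, which has terms of degree less than $3$. So Lemma \ref{lem:lowest} shows that $W$ never occurs in a factorization.
\end{example}

\begin{proof}[Proof of Corollary \ref{cor:hajos}]
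Write the group as $\ZZ_q\times H$ and arrange that \eqref{eq:layers} holds. For $0\le k<p$ let $A^{(k)}$ consist of the points $(x,a)\in A$ with $km\le x<(k+1)m$. Then
$$
A^{(k)}+B=\bigcup_{0\le x<m}\ \bigcup_{y\in\ZZ_q}\{x+km+y\}\times(A_{x+km}+B_y)=A^{(0)}+B+(km,0).
$$
The elements $(km,0)$ form a subgroup of order $p$.
\end{proof}

\section{The Coven--Meyerowitz conditions}\label{s:CM}

\begin{proof}[Proof of Theorem \ref{thm:CM}]
In view of Lemma \ref{lem:T1} and Theorem \ref{known:CM}, it remains to prove the following statement:
\begin{center}
if $A,B\subset\ZZ$ and $A\oplus B=\ZZ_N$, then both $A$ and $B$ satisfy (T2).
\end{center}
We use induction on $N$. For $N=1$ both sets are single points and there is nothing to prove.

Let $N>1$. Choose a prime $p\mid N$ and write $N=qM$ with $q=p^n$ and $p\nmid M$. Put $m=q/p$, and identify $\ZZ_N$ with $\ZZ_q\times\ZZ_M$ by the Chinese remainder theorem. The statement is symmetric in $A$ and $B$, so by Theorem \ref{thm:layers} we may assume that \eqref{eq:layers} holds.

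Call $R\subset\ZZ_q$ a {\bf section} if it contains exactly one element of each residue class modulo $m$. For a section $R$ put
$$
A_R=\{a\in A:\ a\bmod q\in R\}.
$$

\medskip
\noindent{\bf Claim.} For every section $R$ we have $A_R\oplus B=\ZZ_{N/p}$.
\medskip

Fix $(w,z)\in\ZZ_m\times\ZZ_M\cong\ZZ_{N/p}$. By Lemma \ref{lem:split}(1), the pairs $(a,b)\in A\times B$ whose sum lies in the class $(w,z)$ correspond bijectively to the points of $W_{z,w}$, through $(a,b)\mapsto(a\bmod q,\ b\bmod q)$. By \eqref{eq:layers}, this set of $p$ points is a row. Exactly one point of a row has its first coordinate in $R$. This proves the claim.

By the claim and the induction hypothesis, $B$ satisfies (T2), and so does every $A_R$. Next apply Lemma \ref{lem:T1} to both factorizations. The prime powers dividing $N/p$ are those dividing $N$, except for $q$. Hence $q\notin S_B$, and
\begin{equation}\label{eq:S}
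q\in S_A,\qquad S_{A_R}=S_A\setminus\{q\}\quad\text{for every section }R.
\end{equation}

It remains to verify (T2) for $A$. Let $s_1,\dots,s_k\in S_A$ be powers of distinct primes, where we may assume $k\ge2$. Let $\zeta$ be a root of unity of order $s_1\cdots s_k$. We must show that $A(\zeta)=0$.

\smallskip
\noindent{\bf Case 1:} no $s_i$ equals $q$. By \eqref{eq:S} and (T2) for $A_R$, we have $A_R(\zeta)=0$ for every section $R$. Since $\ZZ_q$ is a disjoint union of $p$ sections, $A(\zeta)=0$.

\smallskip
\noindent{\bf Case 2:} one of the $s_i$, say $s_1$, equals $q$. Write $\zeta=\omega\rho$, where $\omega$ has order $q$ and $\rho$ has order $s_2\cdots s_k$. For $x\in\ZZ_q$ put
$$
c_x=\sum_{a\in A,\ a\equiv x\ (\mathrm{mod}\ q)}\rho^a.
$$
By \eqref{eq:S} and (T2) for $A_R$,
$$
\sum_{x\in R}c_x=A_R(\rho)=0\qquad\text{for every section }R.
$$
Any $x\in\ZZ_q$ lies in some section, and replacing $x$ by $x+m$ gives another section. Subtracting the two equations shows that $c_x=c_{x+m}$. Since $\omega^m$ has order $p$,
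$$
A(\zeta)=\sum_{x\in\ZZ_q}c_x\omega^x=\sum_{x=0}^{m-1}c_x\omega^x\sum_{j=0}^{p-1}\omega^{jm}=0.
$$
This completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:period}]
By Theorems \ref{thm:CM} and \ref{known:CM}, a tile $A$ has a tiling of period $L=\operatorname{lcm}S_A$. Since $\#A\ge2$, (T1) gives $L>1$. The number $L$ is a product of elements of $S_A$ belonging to distinct primes, so $A(e^{2\pi i/L})=0$ by (T2). If $D<L/2$, all the terms of this sum would lie in an open half-plane bounded by a line through $0$, and the sum could not vanish. Hence $L\le2D$.

The second assertion follows from Theorem \ref{thm:CM}, because (T1) and (T2) can be checked in time polynomial in $D$ \cite{KM3}.
\end{proof}

\section{Spectrality of tiles}\label{s:line}

The passage from Theorem \ref{thm:CM} to Theorem \ref{thm:line} follows \cite{La2,LW1,LW2,DL}. We give the details for arbitrary bounded measurable sets.

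\subsection{A common spectrum.}
For a finite set $S$ of prime powers, let $\Gamma_S$ be the set of numbers
$$
\sum_{s\in S}\frac{k_s}{s},\qquad k_s\in\ZZ,\quad 0\le k_s<\Phi_s(1).
$$
This is the spectrum constructed by {\L}aba \cite{La2}.

\begin{lemma}\label{lem:spectrum}
Let $A\oplus B=\ZZ_N$, and let $S$ be the set of prime powers dividing $N$ that are not in $S_B$. Then $\Gamma_S\subset N^{-1}\ZZ$, $\#\Gamma_S=\#A$, and the matrix
$$
(\#A)^{-1/2}\big(e^{2\pi i\gamma a}\big)_{\gamma\in\Gamma_S,\ a\in A}
$$
is unitary.
\end{lemma}

\begin{proof}
The inclusion is clear, and $S=S_A$ by Lemma \ref{lem:T1}. Let $\gamma,\gamma'$ come from different choices of digits $k_s,k_s'$. For each prime $p$ at which the digits differ, take the largest power $s$ of $p$ with $k_s\ne k_s'$. Since $0<|k_s-k_s'|<p$, the denominator of $\gamma-\gamma'$ in lowest terms is the product of these prime powers. So $\gamma-\gamma'\notin\ZZ$, and $A(e^{2\pi i(\gamma-\gamma')})=0$ by (T2). Thus the rows of the matrix are orthonormal, and the matrix is square by (T1).
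\end{proof}

The set $\Gamma_S$ depends only on $B$ and $N$. It is therefore a universal spectrum in the sense of \cite{LW2}: it serves all the complements of $B$ at once.

\subsection{Rational tilings.}
The next lemma is due to Lagarias and Wang \cite{LW1} for tiles whose boundary has measure zero. The dilation argument below is in the spirit of \cite{GGRT}.

\begin{lemma}\label{lem:rational}
Let $\Omega\subset\RR$ be a bounded measurable tile. Then some dilate of $\Omega$ tiles $\RR$ with a translation set $B+N\ZZ$, where $N$ is a positive integer and $B\subset\{0,\dots,N-1\}$.
\end{lemma}

\begin{proof}
Let $\Omega$ tile with $T$. Since $|\Omega\cap(\Omega+t)|>0$ for all small $t$, the set $T$ is separated. By Theorem \ref{known:KL} it is a finite union of arithmetic progressions. Their differences are commensurable, for otherwise $T$ would not be separated. So $T$ is periodic, and after a dilation $T=\{\theta_1,\dots,\theta_k\}+\ZZ$ with the $\theta_j$ distinct modulo $1$.

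The function $\sum_{l\in\ZZ}\one_\Omega(x+l)$ is at most $1$ a.e., so it is a.e.\ the indicator of a measurable set $E\subset\TT$. Let
$$
\Sigma=\Big\{\sigma\in\TT^k:\ \sum_{j=1}^k\one_E(x-\sigma_j)=1\text{ a.e.}\Big\}.
$$
This set is closed, because translation is continuous in $L^1(\TT)$. It contains $\theta=(\theta_1,\dots,\theta_k)$. By Lemma \ref{lem:dilation} it contains $\theta+lk\theta$ for every integer $l\ge0$.

Let $C$ be the closure of $\ZZ\theta$ in $\TT^k$ and let $C_0$ be its identity component. Then $C_0$ is a torus of finite index $r$ in $C$. The closure of $\{lk\theta:l\ge0\}$ is the group $kC$, which contains $kC_0=C_0$. Hence $\theta+C_0\subset\Sigma$. Since $r\theta\in C_0$, we can choose $\tau\in C_0$ with $r\tau=r\theta$. The point $\sigma=\theta-\tau$ then lies in $\Sigma$ and satisfies $r\sigma=0$.

Thus $\Omega$ tiles with $\{\sigma_1,\dots,\sigma_k\}+\ZZ$, where the $\sigma_j$ are multiples of $1/r$. Dilating by $N=r$ finishes the proof.
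\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:line}]
Dilations preserve spectrality. By Lemma \ref{lem:rational} we may therefore assume that $\Omega$ tiles with $B+N\ZZ$, where $B\subset\{0,\dots,N-1\}$. For $x\in[0,1)$ put $\Omega_x=\{a\in\ZZ:x+a\in\Omega\}$. The tiling identity on $x+\ZZ$ says that $\Omega_x\oplus B=\ZZ_N$ for almost every $x$.

Let $\Gamma=\Gamma_S$ be the set from Lemma \ref{lem:spectrum}, which does not depend on $x$. Then $\#\Omega_x=\#\Gamma$ a.e., so $|\Omega|=\#\Gamma$. We show that $\Lambda=\Gamma+\ZZ$ is a spectrum of $\Omega$.

Let $f\in L^2(\Omega)$. For $\gamma\in\Gamma$ and $l\in\ZZ$,
$$
\int_\Omega f(x)e^{-2\pi i(\gamma+l)x}\,dx
=\int_0^1e^{-2\pi ilx}\,e^{-2\pi i\gamma x}\sum_{a\in\Omega_x}f(x+a)e^{-2\pi i\gamma a}\,dx.
$$
Parseval's identity on $[0,1]$, followed by Lemma \ref{lem:spectrum}, gives
\begin{align*}
\sum_{\lambda\in\Lambda}\Big|\int_\Omega f(x)e^{-2\pi i\lambda x}\,dx\Big|^2
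&=\int_0^1\sum_{\gamma\in\Gamma}\Big|\sum_{a\in\Omega_x}f(x+a)e^{-2\pi i\gamma a}\Big|^2dx\\
&=\#\Gamma\int_0^1\sum_{a\in\Omega_x}|f(x+a)|^2\,dx
=|\Omega|\int_\Omega|f|^2.
\end{align*}
So the unit vectors $|\Omega|^{-1/2}e^{2\pi i\lambda x}$, $\lambda\in\Lambda$, satisfy Parseval's identity in $L^2(\Omega)$. Applying the identity to one of them shows that it is orthogonal to all the others. Hence they form an orthonormal basis.
\end{proof}

\subsection{Singular measures.}

\begin{proof}[Proof of Corollary \ref{cor:singular}]
(1) We use the projection argument of \cite{KW,KLai}. Let $\nu$ be the image of $\mu$ under $x\mapsto e\cdot x$. Up to a null set, $\nu$ is carried by a bounded tile, so it has a spectrum $\Lambda$ by Theorem \ref{thm:line}. The projection is one-to-one on a Borel set of full measure, so composition with it is a unitary map from $L^2(\nu)$ onto $L^2(\mu)$. This map sends the exponential of frequency $\lambda$ to the exponential of frequency $\lambda e$. Hence $\{\lambda e:\lambda\in\Lambda\}$ is a spectrum of $\mu$.

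(2) It is known \cite{LaW,DHL} that $\mu_{N,A}$ is spectral whenever there is a set $L\subset\ZZ$ for which the matrix $(\#A)^{-1/2}(e^{2\pi ia\ell/N})_{\ell\in L,\,a\in A}$ is unitary. By Lemma \ref{lem:spectrum} we may take $L=N\Gamma_S$.
\end{proof}

\section{Discussion and open questions}\label{s:open}

\subsection{The structure of factorizations.}
Theorem \ref{thm:layers} equates sums of layers. The layers themselves may differ, as the following classical factorization shows.

\begin{example}
Take $\ZZ_{72}=\ZZ_9\times\ZZ_8$ and
$$
A=\{0,1,5,6,12,25,29,36,42,48,49,53\},\qquad B=\{0,8,16,18,26,34\}.
$$
The nonempty layers of $B$ are $B_0=B_7=B_8=\{0,2\}$. The layers of $A$ are
$$
A_0=A_3=\{0,4\},\quad A_6=\{2,6\},\quad A_1=A_4=A_7=\{1\},\quad A_2=A_5=A_8=\{5\}.
$$
Here $A_3\ne A_6$, but $A_3+\{0,2\}=A_6+\{0,2\}$, as \eqref{eq:layers} requires.
\end{example}

The reduction in Section \ref{s:CM} can be reversed. Suppose that $\one_{A_x}*\one_{B_y}=\one_{A_{x+m}}*\one_{B_y}$ for all $x,y$, and that $A_R\oplus B=\ZZ_{N/p}$ for one section $R$. Then $\one_A*\one_B$ is constant on each coset of the subgroup of order $p$, and its sum over each coset is $p$. So $A\oplus B=\ZZ_N$. Together with Theorem \ref{thm:layers}, this gives a recursive description of all factorizations of cyclic groups.

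\subsection{Where the hypotheses enter.}
Kiss, Londner, Matolcsi and Somlai \cite{KLMS} showed that (T2) can fail when the two sets are replaced by nonnegative functions. Our proof does not apply to such functions. It uses integrality to reduce modulo $p$, and it recovers the rows from \eqref{eq:count} because the coefficients there are $0$ or $1$.

Theorem \ref{thm:layers} removes only cyclic Sylow subgroups, so it is consistent with the non-spectral tile in $\ZZ_{60}\times\ZZ_{12}$ found in \cite{Zh}.

Boundedness of $\Omega$ was used only to find a periodic tiling. The proof of Theorem \ref{thm:line} applies unchanged to any set of finite positive measure that has a periodic tiling.

\subsection{Further questions.}
The converse of Theorem \ref{thm:line} is not addressed in this paper. We end with two questions on the tiling side. Lemma \ref{lem:lowest} persists, up to a nonzero constant factor, for multiple tilings whose level is prime to $p$, if $W_z$ is counted with multiplicity. The proof of Lemma \ref{lem:split} does not.

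\begin{question}
Let $\one_A*\one_B$ be constant on $\ZZ_q\times H$, with a value that is small compared with $p$. What replaces \eqref{eq:layers}?
\end{question}

The algorithm in Corollary \ref{cor:period} is polynomial in the diameter, which can be much larger than the length of a description of the set.

\begin{question}
Can one decide whether a finite set $A$ of diameter $D$ tiles $\ZZ$ in time polynomial in $\#A$ and $\log D$?
\end{question}

\end{document}
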